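\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\Sph{{\mathbb S}^2}
\def\eps{\varepsilon}
\def\Int{\operatorname{Int}}
\def\Fix{\operatorname{Fix}}
\def\loc{{\rm loc}}

\begin{document}

\title{Dissipative diffeomorphisms of planar domains\\ with zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the chain-recurrence classes of the area-contracting $C^r$ embeddings, $r>1$, of a compact planar domain into itself which have zero entropy. A class is periodic, or is the limit of a period doubling cascade, or is a quasi-periodic attractor, or contains a cycle. The number of classes of the last two kinds is at most the number of holes of the domain. Hence there are only three mechanisms at the boundary of chaos. This extends the renormalization theorem of Crovisier, Pujals and Tresser, and their description of the set of periods, from the disc to every planar domain, and it removes their assumption of mild dissipation.
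\end{abstract}

\section{Introduction}

Three scenarios are commonly observed when a dissipative system becomes chaotic: periods double infinitely many times, a quasi-periodic attractor breaks, or a cycle of periodic orbits bifurcates. Crovisier, Pujals and Tresser~\cite{CPT} proved that, for a large class of diffeomorphisms of the disc, only the first one occurs. They asked what happens on other attracting domains, for instance on the annulus, where the forced damped pendulum and the dissipative standard map live. We answer this question for all planar domains.

\paragraph{a -- Dissipative diffeomorphisms of planar domains.}
A \emph{planar domain} is a compact connected set $S\subset\RR^2\subset\Sph$ bounded by finitely many disjoint $C^1$ Jordan curves. For a compact set $X$ we let $\beta(X)+1$ be the number of components of $\Sph\setminus X$. Thus $\beta=0$ for the disc and $\beta=1$ for the annulus. A \emph{dissipative diffeomorphism} of $S$ is a $C^r$ embedding $f\colon S\to\Int S$, $r>1$, such that $|\det Df^n|<1$ on $S$ for some $n\geq1$. It may reverse the orientation.

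The results of~\cite{CPT} concern the disc and require \emph{mild dissipation}: for each ergodic measure which is not carried by a sink, the stable manifold of almost every point must separate the disc. Not every dissipative diffeomorphism has this property~\cite{CP2}. We make no assumption of this kind.

\paragraph{b -- Decomposition of the dynamics with zero entropy.}

\begin{definition}
A chain-recurrence class $C$ of $f$ is:
\begin{itemize}
\item[--] \emph{periodic} if it is the orbit of a point or of an arc which is pointwise fixed by an iterate of $f$;
\item[--] \emph{solenoidal} if it is a decreasing intersection of sets $U_k$, where $f(U_k)\subset\Int U_k$, the set $U_k$ is a union of $N_k$ disjoint closed discs that are cyclically permuted, and $N_k\to\infty$;
\item[--] \emph{quasi-periodic} if $C=\bigcap_{n\geq 0} f^n(U)$, where $f(U)\subset\Int U$ and $U$ is a finite union of disjoint closed annuli which are cyclically permuted and contain no periodic point;
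\item[--] \emph{cyclic} if it is not periodic, some iterate $g$ fixes all its recurrent points, and $C$ contains a $g$-invariant circle or a \emph{cycle of arcs}. The latter is a family $(I_i)_{i\in\ZZ/m\ZZ}$ of $g$-invariant arcs or points in $C$ such that an unstable branch leaves $I_i$ at an endpoint and meets the stable set of a fixed point of $I_{i+1}$.
\end{itemize}
\end{definition}

A solenoidal class factors onto an odometer. The points of a quasi-periodic class have a common irrational rotation number (Section~\ref{s.rotation}).

\begin{theorem}\label{t.A}
Let $f$ be a dissipative diffeomorphism of a planar domain $S$, with zero topological entropy.
\begin{itemize}
\item[--] Each chain-recurrence class is periodic, solenoidal, quasi-periodic or cyclic.
\item[--] At most $\beta(S)$ classes are quasi-periodic or cyclic.
\item[--] The union $\Lambda$ of the solenoidal classes is compact. The periodic orbits that are not contained in a given neighborhood of $\Lambda$ have bounded periods.
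\end{itemize}
\end{theorem}

The bound $\beta(S)$ is attained when each inner hole is surrounded by its own attracting circle with irrational rotation number.

\paragraph{c -- Renormalization and the boundary of zero entropy.}
We recall the terminology of~\cite{CPT}. The map $f$ is \emph{renormalizable} if some closed disc $D$ and some $k>1$ satisfy $f^k(D)\subset D$ and $f^i(D)\cap D=\emptyset$ for $0<i<k$. It is \emph{infinitely renormalizable} if there are nested such discs with $k\to\infty$. It is \emph{generalized Morse--Smale} if its periods are bounded and each $\omega$-limit or $\alpha$-limit set is a periodic orbit. The case $\beta(S)=0$ gives the dichotomy of~\cite{CPT} without mild dissipation.

\begin{corollary}\label{c.disc}
A dissipative diffeomorphism of the disc with zero entropy is generalized Morse--Smale or infinitely renormalizable. If it is not renormalizable, each forward orbit converges to a fixed point.
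\end{corollary}

On a general domain, the three classical scenarios are the only ones.

\begin{corollary}\label{c.routes}
If a dissipative diffeomorphism of a planar domain has zero entropy and is a $C^1$ limit of diffeomorphisms with positive entropy, then it has a solenoidal, a quasi-periodic or a cyclic class.
\end{corollary}

\paragraph{d -- Periods.}
The set of periods has the form that Tresser conjectured for the disc, whatever the number of holes.

\begin{theorem}\label{t.B}
In the setting of Theorem~\ref{t.A}, each solenoidal class is contained in a trapped cycle of $N$ discs whose set of periods is exactly $\{N2^j,\ j\geq0\}$. Consequently the set of periods of $f$ is the union of a finite set and of finitely many sequences $\{N_i2^j,\ j\geq 0\}$.
\end{theorem}

\paragraph{e -- Aperiodic classes.}
One part of the classification holds for any value of the entropy.

\begin{theorem}\label{t.C}
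For any dissipative diffeomorphism of a planar domain, a chain-recurrence class without periodic point is solenoidal or quasi-periodic.
\end{theorem}

\paragraph{f -- Earlier work, and what is not proved.}
Besides~\cite{CPT}, the closest work is that of Le Calvez and Tal~\cite{LT}. For homeomorphisms of the sphere without horseshoe, they showed that a transitive set is periodic, infinitely renormalizable in a topological sense, or of irrational type. Their renormalization discs are open and need not be trapped. We use several of their theorems. Passeggi, Potrie and Sambarino~\cite{PPS} proved that an attracting circloid with zero entropy has a single rotation number. Theorem~\ref{t.A} may also be compared with Blokh's decomposition of graph maps~\cite{Bl}.

Under mild dissipation, \cite{CPT} also shows that the map from a solenoidal class to its odometer is injective over almost every point. We do not extend that refinement. We do not treat positive genus either. There the list must be longer, since the time-one map of a dissipative Cherry flow has non-periodic recurrent points in the class of its saddle.

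\paragraph{g -- Summary of the proof.}
Separating stable manifolds are replaced by \emph{walls}. Since $f^n(S)$ has exponentially small area, it is crossed by very short segments, and a wall is the preimage of such a segment. Along an orbit with subexponential derivative, the walls for successive values of $n$ are nested. Together with the Lefschetz formula this gives Theorem~\ref{t.C}.

Walls also show that only countably many rotation numbers occur around a pair of fixed points. By theorems of Franks and of Le Calvez and Tal, the class of a fixed point with positive eigenvalues then has no recurrent points other than fixed ones. We study such a class through a finite graph whose vertices are the quadrants of its saddles. Near the class, either a horseshoe appears, or the successive passages of an orbit get closer and closer to the saddles. Long periodic orbits are thus excluded.

Three ideas are borrowed. The retraction used to find periodic points comes from the closing lemma of~\cite{CP}. Theorem~\ref{t.B} rests on the observation of~\cite{CPT} that three parallel stable curves forbid a relative period larger than two. Proposition~\ref{p.rising} adapts the horseshoes found by Gavrilov and Shilnikov~\cite{GS} near one-sided tangencies; see also~\cite[Section 5]{CPT}.

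\paragraph{h -- Organization of the paper.}
Section~\ref{s.trapping} contains preliminaries, and walls are built in Section~\ref{s.walls}. Theorem~\ref{t.C} is proved in Section~\ref{s.aperiodic}. Sections~\ref{s.rotation} and~\ref{s.cycles} describe the classes which contain periodic points. Theorem~\ref{t.A} and its corollaries are proved in Section~\ref{s.chain}, and Theorem~\ref{t.B} in Section~\ref{s.periods}.

\section{Trapping regions}\label{s.trapping}

In the whole text, $f$ is a dissipative diffeomorphism of a planar domain $S$, and $b\in(0,1)$ is such that $|\det Df^n|=O(b^n)$. The set $A=\bigcap f^n(S)$ has zero area. A \emph{sink} is a periodic point whose eigenvalues have modulus smaller than $1$. Zero entropy is assumed only from Section~\ref{s.rotation} on.

\subsection{Extension to the sphere}
The components of $\Sph\setminus S$ are discs, so $f$ extends to a homeomorphism $F$ of $\Sph$. The map $F^{-1}$ sends the closure of each of these discs into one of them. After composing $F$ with a homeomorphism supported in the discs, we may assume that the return map of $F^{-1}$ on each periodic disc is conjugate to a linear contraction. The periodic points of $F$ outside $S$ are called \emph{sources}. There are at most $\beta(S)+1$ of them, and their basins are the components of $\Sph\setminus A$. The maps $F$ and $f$ have the same entropy. Since $A$ has empty interior,
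\begin{equation}\label{e.beta}
\beta(X)\leq\beta(S)\quad\text{for each compact set }X\subset A.
\end{equation}
An iterate $g=f^n$ is \emph{admissible} if $F^n$ preserves the orientation and fixes each source.

\subsection{Lefschetz formula}
A compact set $V\subset S$ is \emph{trapped} if $f(V)\subset\Int V$. We then write $A_V=\bigcap f^n(V)$. A \emph{trapping region} is a trapped surface $U$ with $C^1$ boundary such that each component of $U$ meets $A_U$ and each component of $\Sph\setminus U$ contains a source. Its components are permuted by $f$. If $V\subset U$ are trapping regions, then $\beta(V)\leq\beta(U)\leq\beta(S)$.

\begin{lemma}\label{l.region}
Each trapped set $V$ contains a trapping region $U$ with $A_U=A_V$. An admissible iterate $g$ acts trivially on the first homology of any of its trapping regions $U$. Its Lefschetz number is therefore
$$L(g|U)=\#\{\text{$g$-invariant components of }U\}-\beta(U).$$
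\end{lemma}
\begin{proof}
Choose a surface between $f(V)$ and $V$ and keep the components that meet $A_V$. Add the complementary components which contain no source, and call $\widehat U$ the result. Then $F(\widehat U)\subset\Int\widehat U$. The large iterates of the added components lie in $S$ and their area tends to zero. Hence $F^n(\widehat U)$ converges to $A_V$, and we take $U=F^n(\widehat U)$ with $n$ large. A class in $H_1(U)$ is determined by its winding numbers around the pairs of sources, and $g$ preserves these numbers.
\end{proof}

\subsection{Chains and exponents}
We use the following standard facts (see~\cite{Ro}). A chain-recurrence class, or \emph{class} for short, is internally chain transitive and is a finite union of classes of $f^n$. Each $\alpha$-limit set, $\omega$-limit set or Hausdorff limit of periodic orbits lies in a single class. For an invariant compact set $X$, let $P(X)$ be the set of points that can be reached from $X$ by $\delta$-chains for every $\delta>0$. It is the intersection of the trapped sets which contain $X$. If $X$ is chain transitive, $P(X)$ is therefore a decreasing intersection of trapping regions whose components are cyclically permuted.

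Let $\lambda^+(\mu)$ be the upper Lyapunov exponent of an ergodic measure $\mu$; the lower one is negative. If $\lambda^+(\mu)<0$, then $\mu$ is carried by a sink. If $\lambda^+(\mu)>0$ and $\mu$ has no atom, then $\mu$ is homoclinically related to a horseshoe~\cite{Ka,BCS}. Consequently:
\begin{equation}\label{e.zero}
\begin{minipage}{0.85\textwidth}
a non-atomic ergodic measure satisfies $\lambda^+=0$ if $f$ has zero entropy, or if the class which carries it has no periodic point.
\end{minipage}
\end{equation}

\section{Walls}\label{s.walls}

We set $\alpha=\min(1,r-1)$ and $\theta=b^{1/3}$, and we fix $\eps>0$ much smaller than $\alpha|\log b|$.

\subsection{Regular points}
For $\ell\geq1$, let $R_\ell$ be the set of points $x\in A$ having a tangent line $E_x$ such that, for all $n,k\geq0$,
$$\|Df^k(f^nx)\|\leq \ell e^{\eps(n+k)},\qquad a_n(x):=\frac{|\det Df^n(x)|}{\|Df^n|E_x\|}\geq \ell^{-1}e^{-\eps n}.$$
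The line $E_x$ is exponentially contracted, while a unit vector $u_x\perp E_x$ satisfies $\|Df^n(x)u_x\|\geq a_n(x)$. Hence $E_x$ is unique, $R_\ell$ is compact, and $E_x$ is continuous on $R_\ell$. The angle between $Df^n(E_x)$ and $Df^n(x)u_x$ is at least $\ell^{-2}e^{-2\eps n}$. Pesin's stable manifold theorem~\cite[Chapter 7]{BP} thus applies along the forward orbit of $x$, with constants that depend only on $\ell$. It gives a curve of uniform size through $x$, which is a graph of small slope over $E_x$ and whose iterates have length tending to $0$. We call it the \emph{leaf} of $x$. An invariant measure without atoms gives zero mass to each leaf.

\begin{lemma}\label{l.regular}
(i) If $\mu$ is ergodic and $\lambda^+(\mu)=0$, then $\mu(R_\ell)>0$ for some $\ell$.

(ii) Let $X$ be an invariant compact set whose ergodic measures all satisfy $\lambda^+=0$. There are $\ell$ and a neighborhood of $X$ such that $\nu(R_\ell)\geq 5/6$ for each ergodic measure $\nu$ which is supported in this neighborhood and satisfies $\lambda^+(\nu)\geq0$.
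\end{lemma}
\begin{proof}
The first item follows from Oseledets' theorem. For the second, the semi-uniform subadditive ergodic theorem~\cite{Sc} gives $m$ such that $\|Df^m\|\leq e^{\eps m/6}$ near $X$. Define $a_m$ with the stable line of $\nu$. The function $\psi=\eps m/6-\log a_m$ is non-negative, and $\int\psi\,d\nu=\eps m/6-m\lambda^+(\nu)\leq\eps m/6$. By the maximal inequality, all its Birkhoff averages under $f^m$ are at most $\eps m$ on a set of measure at least $5/6$. On this set $a_{km}\geq e^{-\eps km}$ for each $k$, so it is contained in $R_\ell$ for some $\ell$ depending only on $f$ and $m$.
\end{proof}

\subsection{Construction of the walls}
We fix $\ell$ and an \emph{ambient surface} $U$, which is either $S$ or a trapping region. Let $x\in R_\ell\cap A_U$.

\begin{definition}
A \emph{wall of level $n$} at $x$, on the side $\pm$, is an arc $W\subset U$ such that:
\begin{itemize}
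\item[--] $W\cap\partial U$ consists of the two endpoints of $W$;
\item[--] $W$ contains a point $x\pm tu_x$ with $\theta^{n+1/2}<t<\theta^n$;
\item[--] $f^n(W)$ is a straight segment of length smaller than $b^{n/2}$, whose angle with $Df^n(x)u_x$ is larger than $\pi/4$.
\end{itemize}
The segment $[x,x\pm tu_x]$ is the \emph{stem} of $W$.
\end{definition}

Let $\widetilde U$ be the universal cover of the component of $U$ which contains $x$. We fix a lift of a small disc around $x$; points and stems in this disc, and hence walls, are lifted accordingly. A lifted wall separates $\widetilde U$ into two open sets.

\begin{proposition}\label{p.walls}
There is $n_0=n_0(\ell,U)$ such that each $x\in R_\ell\cap A_U$ has walls $W^\pm_n$ of every level $n\geq n_0$. For any choice of these walls:
\begin{enumerate}
\item The image by $f^n$ of $W_n^\pm$ and of its stem lies in a ball centered at $f^n(x)$ whose radius tends to $0$ as $n\to\infty$.
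\item Let $H^\pm_n(x)$ be the side of $\widetilde W^\pm_n$ which does not contain $\widetilde x$. Then $H_n^+\cap H_n^-=\emptyset$ and $\overline{H^\pm_n}\subset H^\pm_{n+1}$. Moreover $H^\pm_n$ contains the lift of $x\pm tu_x$ for $\theta^n\leq t\leq\theta^{n_0}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first claim that, for $n$ large, $k\leq n$ and $|z-x|\leq\theta^{n-1}$,
$$\|Df^k(z)-Df^k(x)\|\leq\theta^{\alpha n/2}.$$
Assume this for all $j<k$. Then $\|Df^j\|\leq2\ell e^{\eps n}$ on the ball and $|f^jz-f^jx|\leq 2\ell e^{\eps n}\theta^{n-1}$. The identity
$$Df^k(z)-Df^k(x)=\sum_{j<k}Df^{k-j-1}(f^{j+1}x)\,\big(Df(f^jz)-Df(f^jx)\big)\,Df^j(z)$$
bounds the difference by $O(ne^{3\eps n}\theta^{\alpha n})$, which proves the claim by induction.

The vector $v=Df^n(x)u_x$ has norm at least $\ell^{-1}e^{-\eps n}$. Hence the curve $t\mapsto f^n(x+tu_x)$, $|t|\leq\theta^{n-1}$, has velocity $v+o(\|v\|)$. The lines orthogonal to $v$ through its points with $\theta^{n+1/2}<\pm t<\theta^n$ fill a band of width at least $c\,\theta^ne^{-\eps n}$, for some $c=c(\ell)>0$. The area of $f^n(U)$ is $O(b^n)$. By Fubini's theorem, one of these lines meets $f^n(U)$ in a set of length $O(b^{2n/3}e^{\eps n})$, which is smaller than $b^{n/2}$. Take the component of its intersection with $\Int f^n(U)$ that meets the curve. The preimage of its closure is a wall. Item 1 is clear.

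By the estimate on the velocity, any wall of level $n$ meets the segment $\{x+tu_x,\ |t|\leq\theta^{n-1}\}$ exactly once, and transversally. The four walls $W^\pm_n$, $W^\pm_{n+1}$ are pairwise disjoint. Indeed their images by $f^{n+1}$ have diameter $O(b^{n/2})$, and they contain points whose mutual distances are at least $c'\theta^ne^{-\eps n}$, which is much larger. This gives $H_n^+\cap H_n^-=\emptyset$. It also shows that $\widetilde W^\pm_n$ is contained in $H^\pm_{n+1}$. The complement of $H^\pm_{n+1}$ is connected and contains $\widetilde x$, hence it misses $\overline{H_n^\pm}$. Finally $H^\pm_k$ contains the lift of $x\pm tu_x$ for $\theta^k\leq t\leq\theta^{k-1}$, and we let $k$ range from $n_0$ to $n$.
\end{proof}

Item 1 will be used constantly in the following form: \emph{if $f^n(Y)$ stays at a distance bounded below from $f^n(x)$, then the walls of high level at $x$ and their stems miss $Y$.}

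A \emph{box} is a relatively open subset $B$ of $R_\ell\cap A_U$ which is so small that, for all $x,y\in B$, the leaf of $y$ crosses the segment $\{x+tu_x,\ |t|<\theta^{n_0}\}$. We choose $u_x$ continuous on $B$, and we write $x<y$ if the crossing occurs at some $t>0$. This orders disjoint leaves from left to right. Two points are \emph{distal} if $\inf_{n\geq 0} d(f^nx,f^ny)>0$. Distal points have disjoint leaves. Two points of one orbit are distal when the closure of this orbit has no periodic point.

\begin{corollary}\label{c.order}
Let $x,y$ be distal points of a box. For $n$ large, $\widetilde y\in H^+_n(x)$ if $x<y$, and $\widetilde y\in H^-_n(x)$ if $y<x$.
\end{corollary}
\begin{proof}
The leaf of $y$ joins $y$ to a point $x+tu_x$ with $t\neq0$, and it misses the walls of high level at $x$.
\end{proof}

A wall is \emph{trivial} if it cuts off a disc from $U$. One side of its lift then has compact closure, which projects homeomorphically onto that disc.

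\subsection{Separation}
Walls need not separate $S$. The next lemma is a substitute.

\begin{lemma}\label{l.separation}
Let $\mu$ be an ergodic measure with $\lambda^+(\mu)=0$ whose support $K$ has no periodic point. There are two open sets $G,G'$ which meet $K$ and such that $d(f^n(Y),K)\to0$ for each continuum $Y\subset S$ meeting both of them. Here $d$ is the smallest distance between points of the two sets.
\end{lemma}
\begin{proof}
The ambient surface is $S$. A typical orbit visits a box of positive measure along a set $\Omega$ without isolated points. Take $m>6|\chi(S)|$ and points $y_0<\dots<y_{m+1}$ in $\Omega$. Choose a level $n$ so high that walls and stems at different points $y_i$ are disjoint, and that Corollary~\ref{c.order} applies to each pair. Let $T_i=\widetilde S\setminus(H^-_n(y_i)\cup H^+_n(y_i))$.

We claim that some $T_i$ is compact and projects injectively to $S$. For $1\leq i\leq m$, each lifted wall at $y_i$ separates $T_0$ from $T_{m+1}$. So the claim holds if one of these $2m$ walls is trivial. Otherwise we cut $S$ along them. If a piece $\Sigma$ has $k$ sides coming from walls, the numbers $\chi(\Sigma)-k/2$ add up to $\chi(S)$. This number vanishes for a disc with $k=2$, and it is at most $-k/6$ for any other piece. Hence at most $6|\chi(S)|$ sides belong to the other pieces. The piece containing some $y_i$ is therefore a disc whose two sides are $W^\pm_n(y_i)$. It lifts to $T_i$, which proves the claim.

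Being a wall of level $n$ at $x$ is an open condition on $x\in R_\ell$. Choose $z_1<z_2<z_3<z_4$ in $\Omega$ so close to $y_i$ that we may use $W^\pm_n(y_i)$ as their walls of level $n$. For $k\geq n$, the open sets
$$Z_k=H^+_k(z_1)\cap H^-_k(z_3),\qquad Z'_k=H^+_k(z_3)\cap\Int T_i$$
are disjoint, are contained in $T_i$, and increase with $k$. For some $k_0$ they contain $\widetilde z_2$ and $\widetilde z_4$ respectively. Let $G,G'$ be the projections of $Z_{k_0},Z'_{k_0}$. For each $k\geq k_0$, a continuum which meets $G$ and $G'$ meets the frontier of the projection of $Z_k$. Hence it meets a wall of level $k$ at $z_1$ or $z_3$.
\end{proof}

\section{Aperiodic classes}\label{s.aperiodic}

\subsection{A fixed point beyond a wall}
In the next lemma, trapping regions, regular points and walls are those of $g$.

\begin{lemma}\label{l.fixed}
Let $g$ be an admissible iterate and $V_*\subset\Int U_*$ be connected trapping regions with $\beta(V_*)=\beta(U_*)$. Let $K\subset U_*\setminus V_*$ be the support of a $g$-ergodic measure with $\lambda^+=0$, and assume that $K$ has no periodic point. Then there is $m\geq1$ with the following property. If $U,V\subset U_*$ are connected trapping regions such that $K\subset U\setminus V$ and $V\cap V_*\neq\emptyset$, then $g^m$ has a fixed point in $U\setminus V$.
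\end{lemma}
\begin{proof}
The ambient surface is $U_*$. Since leaves have measure zero, there are $x\in K$ and $j_-,j_+\geq1$ such that $g^{j_-}(x)<x<g^{j_+}(x)$ in a box. We set $m=j_-j_+$.

Given $U$ and $V$, let $W$ be a wall at $x$ of very high level $n$. It misses $V\cup V_*$. Each hole of $V_*$ contains exactly one hole of $U_*$, so $U_*\setminus V_*$ is a union of collars of $\partial U_*$. Hence $W$ cuts off a closed disc $\Delta$ which misses $V_*$, and therefore $V$. By Corollary~\ref{c.order}, $g^j(x)\in\Delta$ for some $j\in\{j_-,j_+\}$. The points $x$ and $g^j(x)$ are distal, so the image by $g^j$ of $W$ and its stem misses $W$. Consequently $g^j(W)\subset\Delta$.

Moving $\partial U$ slightly does not change $A_U$, so we may assume that it is transverse to $g^n(\partial U_*)$. Let $\Omega$ be the component of $U_*\cap g^{-n}(U)$ which contains $x$. It is a compact surface. It contains $W$ because $n$ is large. It contains the continuum $A_U$, hence $g(\Omega)\subset\Omega$. The surface $\Delta'=\Omega\cap\Delta$ is connected, because the frontier of $\Delta$ in $U_*$ is the arc $W\subset\Omega$. A Jordan curve in $\Delta'$ bounds a disc $D\subset\Delta$. The disc $g^n(D)$ has its boundary in $U$ and contains no source, so it lies in $U$. Hence $\Delta'$ is a disc.

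Let $\pi\colon\Omega\to\Delta'$ be a retraction which sends $\Omega\setminus\Delta'$ into the arc $W$. By Brouwer's theorem, $\pi\circ g^j$ has a fixed point $z\in\Delta'$. If $g^j(z)\notin\Delta'$, then $z\in W$, which contradicts $g^j(W)\subset\Delta$. Hence $g^j(z)=z$. This point belongs to $A_U$ and not to $V$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.C}}
Let $C$ be a class without periodic point. We write $P=P(C)$ as a decreasing intersection of trapping regions $U_k$ having $N_k$ cyclically permuted components. By~\eqref{e.zero}, the ergodic measures on $C$ satisfy $\lambda^+=0$.

\paragraph{\it First case: $N_k\to\infty$.}
If one component of $U_k$ is not a disc, then each of them separates two sources, and $\beta(U_k)\geq N_k$. So the components are discs for $k$ large. We take one such $U_k$ as the ambient surface $U$. It remains to prove $P=C$.

Otherwise there is a trapping region $V\subset U$ which meets $P$ and misses $C$. The set $V\cap P$ is forward invariant, so it meets each component of each $U_k$. Let $v$ be the number of components of $V$. Take points $x_1<\dots<x_{2v+1}$ in one box, all on one orbit of $C$. For $k$ large they lie in different components $\Delta_i$ of $U_k$. Some component $V'$ of $V$ meets $\Delta_i$ and $\Delta_j$ with $j\geq i+2$. A wall of high level at $x_{i+1}$ misses the connected set $\Delta_i\cup V'\cup\Delta_j$. But it separates $x_i$ from $x_j$, since the components of $U$ are discs. This contradiction shows that $C$ is solenoidal.

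\paragraph{\it Second case: $N_k$ is eventually constant.}
Let $g$ be an admissible iterate which preserves the components. We replace the $U_k$ by a decreasing sequence of their components, and $P$ by the intersection of these. Let $K\subset C\cap P$ be the support of a $g$-ergodic measure.

\emph{Step 1: $P$ has no periodic point.} Suppose that $p\in P$ is periodic. We may assume $g(p)=p$. We claim that, for each $m\geq1$ and each large $k$, there is a connected trapping region $V\subset\Int U_k$ for $g$ such that
$$\Fix(g^m)\cap U_k\subset V,\qquad V\cap C=\emptyset,\qquad\beta(V)=\beta(U_k).$$
Indeed $C$ cannot be reached by chains from $\Fix(g^m)\cap P$, since $C$ has no periodic point. So this set has a trapped neighborhood $V'$ which misses $C$. For $k$ large, $V'$ contains $\Fix(g^m)\cap U_k$. Lemma~\ref{l.region}, applied to $V'\cap g(U_k)$, gives a trapping region $V''$ containing these points. Let $c\geq 1$ be the number of its $g^m$-invariant components. Comparing Lefschetz numbers gives $1-\beta(U_k)=c-\beta(V'')$. Hence $c=1$ and $\beta(V'')=\beta(U_k)$. The other components are discs, because $g$ acts trivially on $H_1(V'')$. The component $V$ of $p$ therefore satisfies the claim.

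The claim with $m=1$ gives a pair $(U_*,V_*)$, to which Lemma~\ref{l.fixed} associates an integer $m$. The claim for this $m$ contradicts that lemma.

\emph{Step 2: for $k$ large, $U_k$ is an annulus without periodic point.} By Step 1 we have $L(g|U_k)=0$ for $k$ large, so $U_k$ is an annulus. We take one of these annuli as the ambient surface. The continuum $P$ separates its two boundary curves.

Suppose that each $U_k$ contains a periodic point. Since $L(g^n|U_k)=0$ for all $n$, it contains a periodic orbit which is not a sink. Let $\nu_k$ be the invariant measure on this orbit. By~\eqref{e.zero} and Lemma~\ref{l.regular}(ii), there is $\ell$ such that $\nu_k(R_\ell)\geq5/6$ for $k$ large. A limit of the measures $\nu_k|R_\ell$ is non-zero and is dominated by an invariant measure on $P$. Hence it gives no mass to leaves, and its support contains three points $y_-<y<y_+$ of $P$ in a box. So there is a periodic point $q$ in this box with $y_-<q<y_+$. A wall of high level at $q$ misses $P$. It is therefore trivial, and it cuts off a disc which misses $P$. By Corollary~\ref{c.order} this disc contains $y_-$ or $y_+$, a contradiction.

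\emph{Step 3: for such an annulus $U$, the set $A_U$ is chain transitive for $g$.} Otherwise there are a non-empty trapping region $V\subset\Int U$ and a non-empty invariant compact set in $U\setminus V$. The ergodic measures on this set satisfy $\lambda^+=0$. As $L(g^n|V)=0$ for all $n$, the number of components of $V$ equals $\beta(V)\leq1$. So $V$ is an annulus. Lemma~\ref{l.fixed}, with $(U_*,V_*)=(U,V)$, gives a periodic point in $U$, a contradiction.

Hence $C$ is the orbit of $A_U$, and it is quasi-periodic.\qed

\section{Rotation numbers}\label{s.rotation}

From now on $f$ has zero entropy. We need the following results on a homeomorphism $h$ of an annulus, isotopic to the identity, with a lift $\widetilde h$. The first is due to Franks~\cite[Corollary 2.4]{Fr}.

\begin{description}
\item[(F)] Let the annulus be closed. Suppose that an internally chain transitive invariant compact set contains a point with lower rotation number at most $p/q$ and a point with upper rotation number at least $p/q$. Then $h$ has a periodic point with rotation number $p/q$.
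\end{description}

The others are due to Le Calvez and Tal~\cite[Theorems A, B, Proposition F, Theorem G]{LT}. They assume that $h$ has no topological horseshoe, which holds when the entropy vanishes. In the first three the annulus is open.

\begin{description}
\item[(LT1)] A point $z$ with $\omega(z)\neq\emptyset$ has a rotation number, computed along its returns to compact sets, and the points of $\omega(z)$ have the same one. This number is continuous on the set of non-wandering such points.
\item[(LT2)] Two such points have the same rotation number if any neighborhood of either of them has a forward iterate that meets any given neighborhood of the other.
\item[(LT3)] If $\widetilde h$ has no fixed point, no recurrent point has rotation number $0$.
\item[(LT4)] For an orientation-preserving homeomorphism of $\Sph$, each recurrent point which is not fixed lies in an invariant open annulus without fixed point, on which the map is isotopic to the identity.
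\end{description}

An admissible iterate which preserves an annulus of a quasi-periodic class extends to a homeomorphism of a larger closed annulus without periodic point. So (F) shows that the points of the class in this annulus have one and the same irrational rotation number, as announced in the introduction.

\begin{lemma}\label{l.countable}
Let $g=f^n$ be admissible and $z_0\neq z_1$ be fixed points of $F^n$. The compact minimal sets of $F^n$ in the annulus $\Sph\setminus\{z_0,z_1\}$ have only countably many rotation numbers.
\end{lemma}
\begin{proof}
Otherwise there are minimal sets $K_t\subset A$ with rotation number $t$, for uncountably many irrational $t$. By~\eqref{e.zero}, Lemma~\ref{l.separation} applies to $g$ and $K_t$ and gives open sets $G_t,G'_t$. For some $\rho>0$ and uncountably many $t$, both sets contain a ball of radius $\rho$ centered on $K_t$. Two of these minimal sets, $K_s$ and $K_t$ with $s\neq t$, are at Hausdorff distance smaller than $\rho$. So $K_s$ meets $G_t$ and $G'_t$, and conversely.

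Let $D$ be a small open disc around a point of $K_s$ and let $O=\bigcup_{j\geq0}g^j(D)$. This open set contains $K_s$. It has finitely many components, which are cyclically permuted. Each is essential in the annulus, since otherwise $s$ would be rational. Disjoint essential connected open sets are linearly ordered, and $F^n$ preserves this order. Hence $O$ is connected.

Thus $O$ contains a path from $G_t$ to $G'_t$. The iterates of this path lie in $O$ and approach $K_t$. So $\overline O$ meets $K_t$, and contains it by minimality. The same holds with $s$ and $t$ exchanged. Now (LT2) gives $s=t$, a contradiction.
\end{proof}

\begin{proposition}\label{p.recurrent}
Let $g=f^n$ be admissible and let $p$ be a fixed point of $g$ with positive eigenvalues. Then each recurrent point in the class $C$ of $p$ for $g$ is fixed.
\end{proposition}
\begin{proof}
We may assume that $p$ is not a sink, so that $C$ contains no sink. Let $x\in C$ be recurrent and not fixed. It lies in an annulus given by (LT4). By (LT3), applied to each lift, its rotation number there is not an integer. The two components of the complement of this annulus are invariant non-separating continua. By the Cartwright--Littlewood theorem~\cite{CL} they contain fixed points $z_0,z_1$ of $F^n$. The rotation number of $x$ in $\Sph\setminus\{z_0,z_1\}$ is still not an integer.

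We compactify this annulus by replacing each $z_i$ with its circle of rays, on which the derivative acts. If $z_i\in C$, its eigenvalues are real and have a common sign $\sigma$. In this case we also attach a collar $\mathbb S^1\times[0,1]$, and we let the matrix $(1-s)Dg(z_i)+s\sigma\operatorname{Id}$ act on the circle of rays $\mathbb S^1\times\{s\}$. Each orbit in the collar converges in both time directions to a connected set of periodic points, made of the eigendirections and of the circle $s=1$. So the collar is internally chain transitive.

We obtain a homeomorphism of a closed annulus with zero entropy. The preimage of $C$ is internally chain transitive, because the jumps of a chain near $z_i$ can be replaced by chains in the collar. The points over $p$ have an integer rotation number. By (F), all the rationals of some interval are rotation numbers of periodic points. Extend the map as a product to a larger open annulus. By (LT1) and compactness, each number in this interval is the rotation number of a minimal set. With at most two exceptions these minimal sets lie in $\Sph\setminus\{z_0,z_1\}$. This contradicts Lemma~\ref{l.countable}.
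\end{proof}

\section{Cycles}\label{s.cycles}

In this section $g$ is an admissible iterate and $C$ is a class of $g$ which is not a sink. We assume that each recurrent point of $C$ is fixed and has positive eigenvalues. These eigenvalues satisfy $0<\lambda<1\leq\sigma$ and $\lambda\sigma<1$.

\subsection{Dynamics near the fixed points}\label{ss.local}
By the center manifold theorem (see~\cite{BoCr} and~\cite[Section 2]{CPT}), $\Fix(g)\cap C$ is covered by finitely many disjoint invariant normally contracted curves. Each is a circle, or an arc (possibly a point) with endpoints in $\Fix(g)\cap C$. A neighborhood of such a curve is foliated by strong stable manifolds. Along them $g$ projects to an increasing map of the curve, slightly prolonged at its ends.

If one of the curves is a circle, it is an attractor which contains $C$, and each nearby orbit converges to a fixed point. Propositions~\ref{p.isolation} and~\ref{p.loop} below are then immediate. So we assume that all the curves are arcs, and we call them \emph{fixed arcs}.

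At each end of a fixed arc, either there are arbitrarily small forward invariant one-sided neighborhoods, or an unstable branch leaves the arc. We call such a branch an \emph{exit branch}. There are finitely many of them, and they are contained in $A$.

A \emph{quadrant} is a pair $s=(\Gamma,L)$, where $\Gamma$ is an exit branch of a point $p$ and $L$ is a strong stable branch of $p$. We choose $C^1$ coordinates $(\xi,\eta)$ on a small neighborhood of $p$ in which the local branches are $\Gamma_\loc=(0,1)\times\{0\}$ and $L_\loc=\{0\}\times(0,1)$. We set $Q_s=(0,1]^2$. The quadrant determines a side of $\Gamma$, which $g$ preserves.

A \emph{passage} in $s$ is a piece of orbit in $Q_s$ which cannot be extended within $Q_s$ in either direction. It is finite. Its \emph{depth} $D$ is the value of $-\log\xi$ at its first point, and its \emph{exit depth} $D^+$ is the value of $-\log\eta$ at its last point. Consider an orbit which comes very close to $\Fix(g)\cap C$ and does not lie on an exit branch. Either it then makes a very deep passage, or it converges to a fixed point without any further passage.

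In these coordinates $g$ multiplies $\xi$ and $\eta$ by continuous factors, which equal $\sigma$ and $\lambda$ at $p$. A passage spends a bounded time outside any given neighborhood of $p$. Hence, as $D\to\infty$, its length $T$ tends to infinity and
\begin{equation}\label{e.passage}
D=(\log\sigma+o(1))\,T,\qquad D^+=(|\log\lambda|+o(1))\,T.
\end{equation}
Since $\lambda\sigma<1$, there is $\kappa>0$ such that $D^+\geq(1+2\kappa)D$ for all deep passages.

\subsection{The graph of quadrants}

\begin{definition}
Let $s=(\Gamma,L)$ and $s'=(\Gamma',L')$ be quadrants. We use the coordinates of $s'$.
\begin{itemize}
\item[--] There is a \emph{rising} arrow $s\to s'$ if $\Gamma$ contains an arc which has one endpoint on $L'_\loc$ and otherwise lies in $Q_{s'}$.
\item[--] If there is no such arc, then near each point of $\Gamma\cap L'_\loc$ the curve $\Gamma$ lies in $\{\xi\leq0\}$ and is tangent to $L'$. In this case we draw an arrow $s\to s'$ if, at one such point, the side of $\Gamma$ determined by $s$ faces $\{\xi>0\}$. The arrow is \emph{full} if $L'_\loc$ contains a fundamental domain of $\Gamma$, and \emph{touching} otherwise.
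\end{itemize}
\end{definition}

If $s\to s'$ is full, each deep passage in $s$ is followed after a bounded time by a passage in $s'$ of depth $D^++O(1)$.

We fix $\eta_0>0$ small, then $h>0$ small, and we call $Z_s=(0,h]\times[\eta_0,1]$ the \emph{entrance} of $s$. For a quadrant $u=(\Gamma,L)$ and a compact arc $J\subset\Gamma$, we fix a large $k$ and write $g^{-k}(J)=[a,a']\times\{0\}$. A \emph{strand along $J$ with depth in $[E,E']$} is the image by $g^k$ of a path in $[a,a']\times[e^{-E'},e^{-E}]\subset Q_u$ which joins $\{\xi=a\}$ to $\{\xi=a'\}$.

To each arrow $u\to s$ which is not full we attach an arc $J$ of the branch of $u$, as follows. Below, $c>0$ is a constant and $E$ is large.

\begin{description}
\item[(R)] If the arrow is rising, $J$ is a short arc as in the definition. There is $D_0$ such that each strand along $J$ with depth in $[E,E']$ contains a path in $Z_s$ from $\{\xi\geq e^{-D_0}\}$ to $\{\xi\leq c^{-1}e^{-E}\}$.
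\item[(T)] If the arrow is touching, take a point of tangency as in the definition and iterate it once. The maximal arc through it which is common to the two branches contains no fundamental domain, so it is compact. We obtain $J$ by prolonging it slightly, up to a point with $\xi<0$. Each strand along $J$ with depth in $[E,E']$ contains a path from $\{\xi\geq ce^{-E'}\}$ to $\{\xi=0\}$, which lies in $Z_s$ except for its last point.
\end{description}

\begin{lemma}\label{l.strand}
Let $s\to\dots\to u$ be a sequence of full arrows (possibly empty, with $u=s$). Let $J$ be a compact arc in the branch of $u$, and let $D_0>0$. For each large $D$ there are $D'$, $N$ and two disjoint compact sets $K_1,K_2$ with the following property. Each path in $Z_s$ from $\{\xi\geq e^{-D_0}\}$ to $\{\xi\leq e^{-D}\}$ has a subpath in $K_1$ and a subpath in $K_2$, each of which is sent by some $g^n$, $n\leq N$, onto a strand along $J$ with depth in $[(1+\kappa)D,D']$.
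\end{lemma}
\begin{proof}
A point $x\in Z_s$ makes successive passages in $s,\dots,u$. Let $\tau(x)$ be the time when the last one ends, let $d^+(x)$ be its exit depth, and let $d(x)=-\log\xi(x)$. We let $d\to\infty$ and apply~\eqref{e.passage} to each passage. If $\sigma>1$ for all the quadrants involved, then $\tau\sim c_1d$ and $d^+\sim c_2d$, with $c_1>0$ and $c_2\geq1+2\kappa$. Otherwise $\tau/d\to\infty$. In that case we also have $d^+\geq c_3\tau$ with $c_3>0$, because the length of each passage is at least a fixed multiple of the length of the previous one.

Fix a large integer $M$, depending on $J$, and set
$$t=\min\{\tau(x):d(x)\geq D\}-3M.$$
In both cases $t\to\infty$ with $D$, and the infimum of $d^+-(1+\kappa)D$ on $\{\tau\geq t-1\}$ tends to $+\infty$. For $D$ large we also have $\tau\leq t$ on $\{d\leq D_0\}$.

Locally, $\tau$ takes at most two values, which are consecutive. So for $t'=t$ and for $t'=t+2M$, the given path has a subpath in $\{t'-1\leq\tau\leq t'+M+1\}$ with $\tau=t'$ at one end and $\tau=t'+M$ at the other. Let $K_1,K_2$ be the closures of these two sets. They are disjoint compact subsets of $\{\xi>0\}$, so $d^+$ is bounded on them. The image of the subpath by $g^{t'-1}$ lies in $Q_u$ and runs along about $M$ fundamental domains of the local unstable branch, with $-\log\eta=d^++O(M)$. For $M$ large it crosses the strip $a\leq\xi\leq a'$, which gives the strand.
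\end{proof}

\begin{proposition}\label{p.rising}
No cycle of the graph contains a rising arrow.
\end{proposition}
\begin{proof}
Let $u_i\to s_i$, $i\in\ZZ/m\ZZ$, be the successive arrows of a cycle which are not full, and let $J_i$ be their arcs. Assume that $u_1\to s_1$ is rising. Choose $D_0$ such that (R) holds for all the rising arrows, and then $D$ large. Let $\mathcal P$ be the set of paths in $Z_{s_1}$ from $\{\xi\geq e^{-D_0}\}$ to $\{\xi\leq e^{-D}\}$.

By Lemma~\ref{l.strand}, each path of $\mathcal P$ has subpaths in $K_1$ and in $K_2$ which give strands along $J_2$. We follow each of them around the cycle. Suppose that we have reached a strand along $J_i$, with depth in some fixed interval $[(1+\kappa)D,D'_i]$. If $u_i\to s_i$ is rising, (R) gives a path in $Z_{s_i}$ from $\{\xi\geq e^{-D_0}\}$ to $\{\xi\leq e^{-D}\}$, and Lemma~\ref{l.strand} applies with the same $D$. If it is touching, (T) allows us to apply Lemma~\ref{l.strand} with larger values of $D_0$ and $D$, which depend only on $D'_i$. In both cases we get, in bounded time, a strand along $J_{i+1}$ with depth in a fixed interval $[(1+\kappa)D,D'_{i+1}]$.

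After one turn, (R) gives a path of $\mathcal P$. So there is $N$ such that each path of $\mathcal P$ has a subpath in $K_1$ and a subpath in $K_2$ which are sent to paths of $\mathcal P$ by iterates of order at most $N$. By induction there are $2^n$ orbits which are $d(K_1,K_2)$-separated before time $nN$. The entropy is positive, a contradiction.
\end{proof}

\subsection{Orbits near the class}

\begin{lemma}\label{l.next}
Consider a sequence of passages in $s=(\Gamma,L)$ whose depths tend to infinity and whose last points converge to $y\in\Gamma\cap C$. Assume that each of these orbits makes a further passage after a time which tends to infinity, and that the orbit of $y$ converges to a fixed point.

Then, along a subsequence, there is an arrow $s\to s'$ such that the given passages are followed after a bounded time by passages in $s'$ whose depths tend to infinity. If the arrow is not rising, the new passages are deeper than the given ones.
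\end{lemma}
\begin{proof}
The orbits follow that of $y$ for a long time and then make a passage. By Section~\ref{ss.local}, there are $k$ and a quadrant $s'=(\Gamma',L')$ such that $g^k(y)\in L'_\loc$ and, along a subsequence, the $k$-th iterates $x_n$ of the last points lie in $Q_{s'}$. Assume that there is no rising arrow $s\to s'$. Near $g^k(y)$ the branch $\Gamma$ is then a graph $\xi=\varphi(\eta)\leq0$. The point $x_n$ lies on the side of $\Gamma$ determined by $s$, at distance $O(e^{-D^+})$, and $\xi(x_n)>0$. So there is an arrow $s\to s'$. Moreover $\xi(x_n)=O(e^{-D^+})$, so the new depth is at least $D^+-O(1)>D$.
\end{proof}

\begin{lemma}\label{l.spiral}
Let $s=(\Gamma,L)$ and let $y\in\Gamma\cap C$ be a point whose orbit does not converge to a fixed point. Let $\Sigma(y)$ be the set of quadrants in which it makes arbitrarily deep passages. Then $\Sigma(y)$ contains a cycle of full arrows, or the end of a rising arrow issued from $s$.
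\end{lemma}
\begin{proof}
We first find a cycle in $\Sigma(y)$. Say that an invariant compact set $K\subset\omega(y)$ is \emph{active} if, for each $n$, its $1/n$-neighborhood contains a piece of the orbit of $y$ having $n$ passages of depth at least $n$. Let $z\in\{y\}\cup\omega(y)$ be a point whose orbit does not converge. The set $\omega(z)$ contains a recurrent point, hence a fixed point. So $z$ makes arbitrarily deep passages, and $\omega(z)$ is active. By Zorn's lemma there is a minimal active set $K$. The orbit of each $z\in K$ converges to a fixed point: otherwise $\omega(z)=K$ contains $z$, which is then recurrent and not fixed.

Take pieces of orbit as in the definition, and apply Lemma~\ref{l.next} repeatedly, starting from their first passage of depth at least $n$. At each step the limit point lies in $K$. We obtain an infinite path in $\Sigma(y)$, hence a cycle. By Proposition~\ref{p.rising} it has no rising arrow. Suppose that it has a touching arrow $u\to s'=(\Gamma',L')$.

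The curve $L'_\loc$ is not contained in $A$. Indeed the branch of $u$ lies in $A$, and it leaves $L'_\loc$ and comes back to it infinitely many times; this would contradict~\eqref{e.beta}. So $L'_\loc$ contains a forward orbit disjoint from $A$. Hence there is a rectangle $[0,h']\times[\eta_1,\eta_2]\subset\overline{Z_{s'}}$ whose horizontal sides miss $A$ and which is visited by all the deep passages in $s'$.

The branch $\Gamma$ contains the orbit of $y$, so it has points in this rectangle with $\xi>0$ arbitrarily small. From such a point it must leave the rectangle through a vertical side. If it leaves through $\{\xi=0\}$, the arrow $s\to s'$ is rising. Otherwise $\Gamma$ contains, for each $D$, a path in $Z_{s'}$ from $\{\xi=h'\}$ to $\{\xi\leq e^{-D}\}$. Let $u'\to s''$ be the next touching arrow of the cycle. By Lemma~\ref{l.strand}, $\Gamma$ contains a deep strand along the arc attached to it. By (T), the arrow $s\to s''$ is rising.
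\end{proof}

\begin{proposition}\label{p.isolation}
(i) No sequence of non-fixed periodic orbits of $g$ converges to a subset of $C$.

(ii) A backward orbit whose $\alpha$-limit set lies in $C$ converges to a fixed point.
\end{proposition}
\begin{proof}
Consider a sequence of periodic orbits, or a backward orbit, which contradicts the statement. It accumulates on a fixed point of $C$, so the set $\Sigma$ of quadrants in which it makes arbitrarily deep passages is not empty. There is no cycle of full arrows in $\Sigma$. Indeed a deep passage in such a cycle is followed forever, at bounded intervals, by deeper and deeper ones. This is impossible for a periodic orbit. It is impossible for the backward orbit too, since the passages near time $0$ have bounded depth.

Let $\Sigma_0$ be a terminal strongly connected component of the graph restricted to $\Sigma$. Each arrow from $\Sigma_0$ to $\Sigma$ ends in $\Sigma_0$ and lies on a cycle. Hence it is not rising.

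In case (i), we select on each orbit its deepest passage in $\Sigma_0$. In case (ii), we select for each $n$ the last passage in $\Sigma_0$ which has depth at least $n$ and ends before time $0$. Along a subsequence, these passages lie in one quadrant $s$, their depths tend to infinity, and their last points converge to some $y\in C$. We have $\Sigma(y)\subset\Sigma$. By Lemma~\ref{l.spiral}, the orbit of $y$ converges to a fixed point. By Lemma~\ref{l.next}, the selected passages are followed after a bounded time by deeper passages in $\Sigma_0$. In case (ii) these end before time $0$, since their depths tend to infinity. This contradicts our selection.
\end{proof}

\subsection{Cycles surround holes}

\begin{proposition}\label{p.loop}
Assume that $C$ is not a point or an arc of fixed points. Then $C$ is an invariant circle or contains a cycle of arcs. Moreover there is a compact set $Y\subset P(C)$ such that $\beta(X\cup Y)>\beta(X)$ for each compact set $X\subset A\setminus C$.
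\end{proposition}
\begin{proof}
If $C$ lies in one of the circles of Section~\ref{ss.local}, it is the whole circle and we take $Y=C$. Otherwise, by Proposition~\ref{p.isolation}(ii), each point of $C$ lies on a fixed arc or on an exit branch. A chain transitive subset of a fixed arc is a point or an arc of fixed points. So $C$ meets an exit branch.

Let $\Gamma$ be an exit branch which meets $C$, and let $p$ be the endpoint of the fixed arc $I$ from which it leaves. Fix a small compact neighborhood $N$ of $I$. Take finer and finer chains in $C$ from a point of $\Gamma\setminus N$ to $p$, and let $y$ be a limit of their last points outside $\Int N$. The forward iterates of $y$ stay in $N$, so they converge to a fixed point $q\in I$. Projecting the chains along the stable foliation shows that the arc $[q,p]\subset I$ is contained in $C$. The point $y$ is not on a fixed arc, so it lies on an exit branch which meets $C$. Repeating this construction, we find distinct exit branches $\Gamma_i$, $i\in\ZZ/m\ZZ$, and arcs $I_i=[q_i,p_i]\subset C$ such that $\Gamma_i$ leaves from $p_i$ and meets the stable set of $q_{i+1}$. This is a cycle of arcs. We set $Y=\bigcup_i(I_i\cup\overline{\Gamma_i})$.

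Fix compact fundamental domains $\gamma_i\subset\Gamma_i$. Let $\Omega$ be the set of limits of sequences $g^{n_k}(w_k)$ with $w_k\in\bigcup\gamma_i$ and $n_k\to+\infty$. We claim that $\Omega$ does not contain $\bigcup\Gamma_i$. Otherwise we can choose inductively small closed discs $D_k$ centered at points $w_k\in\bigcup\gamma_i$, and large integers $n_k$, such that $g^{n_k}(D_{k+1})\subset D_k$. We may take $g^{n_k}(D_{k+1})$ so close to $w_k$ that one of its backward iterates is $1/k$-close to some $p_i$. The nested compact sets $g^{n_0+\dots+n_k}(D_{k+1})$ have a common point. Its $\alpha$-limit set contains some $p_i$, so it lies in $C$, and it also meets $\bigcup\gamma_i$. This contradicts Proposition~\ref{p.isolation}(ii).

The set $\Omega$ is closed and invariant. Hence, for some $i$, there are points $z\in\Gamma_i\setminus\Omega$ arbitrarily close to $p_i$. We choose one outside $X$. Near $z$ the set $Y$ is an arc, and $Y$ remains connected when this open arc is removed. So the two sides of the arc lie in different components of $\Sph\setminus Y$; otherwise a Jordan curve would cross $Y$ only at $z$. They lie in the same component of $\Sph\setminus X$. Since $Y$ has empty interior, $\beta(X\cup Y)>\beta(X)$.
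\end{proof}

\section{Chain-recurrent dynamics}\label{s.chain}

\subsection{Proof of Theorem~\ref{t.A}}
Theorem~\ref{t.C} describes the classes without periodic point. Let $C$ be a class containing a periodic point $p$, which we may assume is not a sink. Take an admissible iterate $g$ which fixes $p$ with positive eigenvalues. By Proposition~\ref{p.recurrent}, the class of $p$ for $g$ satisfies the assumptions of Section~\ref{s.cycles} for $g^2$. By Proposition~\ref{p.loop}, $C$ is periodic or cyclic.

Let $C_1,\dots,C_m$ be distinct classes which are quasi-periodic or cyclic. We number them so that $P(C_i)\cap C_j=\emptyset$ for $i<j$. Let $Y_j\subset P(C_j)$ be given by Proposition~\ref{p.loop} if $C_j$ is cyclic. If it is quasi-periodic, it separates the sphere and we set $Y_j=C_j$. The numbers $\beta(Y_1\cup\dots\cup Y_j)$, $0\leq j\leq m$, are strictly increasing. By~\eqref{e.beta}, $m\leq\beta(S)$.

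A Hausdorff limit of periodic orbits whose periods tend to infinity lies in one class. This class has no periodic point by Proposition~\ref{p.isolation}(i). It is not quasi-periodic, since such a class has a neighborhood without periodic point. So it is solenoidal, which gives the bound on the periods. Finally, each cycle of $N_k$ discs contains a periodic orbit of period $N_k$. So a Hausdorff limit of solenoidal classes, which lies in one class, contains a limit of periodic orbits whose periods tend to infinity. Hence $\Lambda$ is compact.\qed

\subsection{Proof of Corollaries~\ref{c.disc} and~\ref{c.routes}}
Assume that all the classes of $f$ are periodic. By Theorem~\ref{t.A} the periods are bounded. So an admissible iterate $g$ fixes all the chain-recurrent points, with positive eigenvalues except possibly at sinks. By Section~\ref{ss.local} and Proposition~\ref{p.isolation}(ii), $f$ is generalized Morse--Smale. The set $\Fix(g)$ is covered by finitely many sinks and locally invariant normally contracted curves. These persist under $C^1$ perturbations~\cite{BoCr}, and the chain-recurrent set is upper semi-continuous. Hence, as in~\cite[Section 6]{CPT}, the chain-recurrent set of a diffeomorphism $C^1$ close to $f$ lies in finitely many points and curves, and its entropy vanishes. This proves Corollary~\ref{c.routes}.

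On the disc there is no quasi-periodic or cyclic class. So either $f$ has a solenoidal class and is infinitely renormalizable, or we are in the situation above. It remains to show that, if $f$ is not renormalizable, all its periodic points are fixed.

Let $q$ be periodic and not fixed. It is not a sink, and it repels on both sides of its center curve: otherwise a small disc around $q$, or a small rectangle bounded by strong stable manifolds, would be a renormalization disc. So $q$ is isolated in $\Fix(g)$ and has index $-1$. Such points cannot accumulate on $\Fix(f)$, since between two of them on a center curve there is a periodic point which does not repel on both sides. Hence their number $n$ is finite. The fixed points of $f$ with an eigenvalue at most $-1$ have index $1$ for $f$ and at most $1$ for $g$. The rest of $\Fix(f)$ has the same index for $f$ and for $g$. Therefore $1=L(g)\leq L(f)-n=1-n$, and $n=0$.\qed

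\section{Set of periods}\label{s.periods}

Let $C$ be a solenoidal class. Lemma~\ref{l.regular}(ii) gives $\ell$ and a trapped cycle of discs $U_0\supset C$ with the following property: a periodic orbit in $U_0$ which is not a sink has at least $5/6$ of its points in $R_\ell$. We take $U_0$ as the ambient surface, so that each wall separates its component. We cover $R_\ell\cap A_{U_0}$ by $s$ boxes. Then we choose a trapped cycle $U\subset U_0$ of $N\geq34s^3$ discs which contains $C$. The periods in $U$ are multiples of $N$.

\begin{lemma}\label{l.aligned}
Let $O\subset U$ be a periodic orbit of period $n$ which is not a sink. Let $n=kn'$, where $N$ divides $n'$ and $k\geq3$. Then some orbit of $f^{n'}$ in $O$ contains three points $x,x',x''$ such that $x\in R_\ell$ and walls at $x$ of arbitrarily high level separate $x'$ from $x''$.
\end{lemma}
\begin{proof}
An orbit of $f^{n'}$ with at most two points in $R_\ell$ has at least one third of its points outside $R_\ell$. So at most half of the orbits of $f^{n'}$ in $O$ are of this kind. Hence at least $N/2$ discs of $U$ contain a triple of points of $R_\ell$ which lie on one orbit of $f^{n'}$. Among these ordered triples, $17$ lie in the same ordered triple of boxes. Applying the Erd\H{o}s--Szekeres theorem twice, we find three discs $\Delta_1,\Delta_2,\Delta_3$ such that, in each of the three boxes, the point of $\Delta_2$ lies between those of $\Delta_1$ and $\Delta_3$.

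Take a wall of high level at each of the three points of $\Delta_2$. These walls, together with their stems, are pairwise disjoint and miss $\Delta_1\cup\Delta_3$. By Corollary~\ref{c.order}, each of them separates $\Delta_1$ from $\Delta_3$ in a disc. So one of them separates the other two, and hence also the two corresponding points. The same point is in the middle for infinitely many levels.
\end{proof}

\begin{proposition}\label{p.half}
If $U$ contains a point of period $n>N$, then $n$ is even and $U$ contains a point of period $n/2$.
\end{proposition}
\begin{proof}
Assume that $U$ has no point of period $n/2$; this includes the case where $n$ is odd.

\emph{Step 1: for each orbit $O\subset U$ of period $n$, the set $P(O)$ has $n$ components.} This is clear for a sink. Otherwise let $n'$ be the number of components. It divides $n$ and is a multiple of $N$. The set $P(O)$ has a trapped neighborhood in $U$ made of $n'$ discs, so $n'$ is a period and $n'\neq n/2$. Suppose that $k=n/n'\geq3$. Let $x,x',x''$ be given by Lemma~\ref{l.aligned}. For $i\in\ZZ/k\ZZ$, let $x_i=f^{in'}(x)$ and let $P_i$ be the set of points that can be reached from $x_i$ by chains of $f^n$. Each $P_i$ is an $f^n$-invariant continuum, and $\bigcup P_i$ is a component of $P(O)$.

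The intersection graph of the sets $P_i$ is connected, so it has a vertex whose removal does not disconnect it. It is invariant under translations, so this holds for every vertex. Hence $Q=\bigcup_{i\neq0}P_i$ is an $f^n$-invariant continuum. It contains $x'$ and $x''$, so it meets walls at $x$ of arbitrarily high level. Therefore $x\in Q$, that is, $x_0\in P_i$ for some $i\neq0$.

Applying the powers of $f^{in'}$, we see that $x_0$ and $x_i$ lie in the same class $I$ of $f^n$. By Theorem~\ref{t.A} for $f^n$ on a disc of $U$, this class is an arc of periodic points. Let $d$ be the least positive integer such that $f^d(I)=I$. It is a proper divisor of $n$. The map $f^{2d}$ is the identity on $I$, so $n=2d$. A fixed point of $f^d$ in $I$ has period $n/2$, a contradiction.

\emph{Step 2: counting indices.} Since there is no point of period $n/2$, the points of period $n$ in $U$ form a compact set. By Step 1, each of them lies in the interior of a trapped set without points of smaller period. Hence they all lie in a trapping region $V\subset U$ without points of smaller period. The components of $V$ are discs.

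Let $\operatorname{M\ddot ob}$ be the M\"obius function. For $X=U$ or $X=V$ we set
$$I_n(X)=\sum_{d\mid n}\operatorname{M\ddot ob}(n/d)\,L(f^d|X).$$
We have $I_n(V)=L(f^n|V)>0$. On the other hand $L(f^d|U)$ equals $N$ if $N$ divides $d$, and $0$ otherwise. So $I_n(U)=0$.

The difference comes from the fixed points of $f^n$ in $U\setminus V$, whose periods are at most $n/3$. Make them hyperbolic by a $C^1$ small perturbation. By dissipation, a point of period $d$ produces only points of period $d$, and points of period $2d$ whose leading eigenvalue is positive. A hyperbolic orbit of period $d$ contributes to $I_n$ only if $d=n$, or if $d=n/2$ and it has an eigenvalue smaller than $-1$ (see~\cite{CMY}). Neither case occurs. Hence $I_n(U)=I_n(V)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.B}]
The periods in $U$ are multiples of $N$, and they are unbounded because $C$ is solenoidal. By Proposition~\ref{p.half} they form the set $\{N2^j,\ j\geq0\}$. The compact set $\Lambda$ is covered by the interiors of finitely many such cycles of discs. By Theorem~\ref{t.A}, the periodic orbits outside them have bounded periods.
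\end{proof}

\end{document}
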